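\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\calA}{\mathcal A}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[subsection]
\renewcommand{\thetheorem}{\thesubsection.\Alph{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Growth of maps, entropy and residual finiteness of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
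\maketitle

\begin{abstract}
We determine which finitely generated groups act faithfully on a closed
surface of genus at least two by area-preserving diffeomorphisms that are
isotopic to the identity and have zero topological entropy. They are exactly
the residually finite rationally solvable groups of Agol. Each of them has an
action in which the differential of every non-trivial element grows linearly,
the slowest rate allowed by a theorem of Polterovich. We also answer a question
of Polterovich by showing that from dimension three on there is no lower bound
for the growth of volume-preserving diffeomorphisms supported in a ball.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Growth of maps and structure of groups}

All diffeomorphisms in this paper are of class $C^\infty$. The \emph{growth
sequence} of a diffeomorphism $f$ of a closed Riemannian manifold is
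$$\Gamma_n(f)=\max\big(\|df^n\|_\infty,\ \|df^{-n}\|_\infty\big).$$
The notation $a_n\succeq b_n$ means that $a_n/b_n$ is bounded away from zero,
and $a_n\sim b_n$ means that $b_n\succeq a_n$ as well. Following \cite{P}, we
call $f$ \emph{hyperbolic} if $\Gamma_n(f)$ grows exponentially. A map that is
not hyperbolic has zero topological entropy.

Throughout, $\Sigma$ is a closed oriented surface of genus $\ge2$ with an area
form, $\Symp_0(\Sigma)$ is the group of its area-preserving diffeomorphisms
isotopic to the identity, and $\Ham(\Sigma)$ is the Hamiltonian subgroup.
Polterovich \cite{P} proved that $\Gamma_n(f)\succeq n$ for every
$f\in\Symp_0(\Sigma)\setminus\{1\}$. He used the same circle of ideas to show
that several classes of groups, among them non-uniform lattices of higher rank,
do not embed in $\Symp_0(\Sigma)$.

This raises the question of how the growth of the elements is related to the
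algebraic structure of the group they form. Which groups can act with the
minimal, linear, growth? Which can act without hyperbolic elements, or without
entropy? Our main result says that the three questions have the same answer, and
that the answer is a class of groups known from $3$-manifold topology.

\begin{theorem}\label{main}
For a finitely generated group $G$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $G$ embeds in $\Symp_0(\Sigma)$ so that all its elements have
zero topological entropy.
\item[\rm(ii)] $G$ embeds in $\Symp_0(\Sigma)$ so that none of its elements is
hyperbolic.
\item[\rm(iii)] $G$ embeds in $\Ham(\Sigma)$ so that $\Gamma_n(g)\sim n$ for
every $g\ne1$.
\item[\rm(iv)] $G$ is residually finite rationally solvable.
\end{itemize}
\end{theorem}

The term in (iv) is defined in 1.2. The implications
(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. The main one,
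(i)$\Rightarrow$(iv), occupies \S\S3--4, and (iv)$\Rightarrow$(iii) is proved in
5.1. The action built there is supported in a disc, so the theorem also holds
for compactly supported area-preserving diffeomorphisms of the open disc.

\subsection{Residually finite rationally solvable groups}

\begin{definition}[Agol \cite{A1}]\label{rfrs}
A group $G$ is \emph{residually finite rationally solvable} (RFRS) if it has
normal subgroups of finite index $G=G_0\supset G_1\supset\dots$ with trivial
intersection, such that $G_{i+1}$ contains the kernel of
$G_i\to H_1(G_i;\mathbb Q)$ for all $i$.
\end{definition}

Right-angled Artin groups and fundamental groups of closed hyperbolic
$3$-manifolds have RFRS subgroups of finite index \cite{A1,A2}. These subgroups
therefore act on $\Sigma$ with linear growth. In the other direction we get the
following alternative.

\begin{corollary}\label{cor}
Let $G\subset\Symp_0(\Sigma)$ be a non-trivial finitely generated group. Either
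$G$ contains an element of positive entropy, or all of the following hold.
\begin{itemize}
\item[\rm(a)] $G$ is residually a finite solvable group.
\item[\rm(b)] Every $f\ne1$ lies in a subgroup of finite index that has a
homomorphism to $\ZZ$ not vanishing on $f$.
\item[\rm(c)] A subgroup of finite index in $G$ maps onto $\ZZ$ with finitely
generated kernel if and only if the first $L^2$-Betti number of $G$ is zero.
\end{itemize}
\end{corollary}

Here (a) follows from the definition, (b) from Lemma \ref{access} below, and (c)
from Kielak's theorem on RFRS groups \cite{Ki}.

Some groups do act on $\Sigma$, but only with positive entropy.

\begin{example}
Take five disjoint congruent round discs in a Darboux chart. Choose two
Hamiltonian diffeomorphisms that permute the discs by translations and induce
generators of the alternating group $A_5$. Let $G$ be generated by these and by
a non-trivial radial twist supported in the first disc. The conjugates of the
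twist generate $\ZZ^5\subset G$. Let $L\subset\ZZ^5$ consist of the vectors
whose coordinates sum to zero. The group $A_5$ is perfect, and $L$ is spanned by
the vectors $\sigma v-v$ with $\sigma\in A_5$ and $v\in L$. So if a subgroup of
$G$ contains $L$ and maps onto $A_5$, then so does its commutator subgroup.
Hence every chain as in Definition \ref{rfrs} contains $L$ in its intersection,
and $G$ is not RFRS. By Theorem \ref{main}, \emph{every} embedding of $G$ in
$\Symp_0(\Sigma)$ has an element of positive entropy.
\end{example}

\subsection{Earlier work and the idea of the proof}

The known restrictions on subgroups of $\Symp_0(\Sigma)$ mostly exclude
particular features. Franks and Handel \cite{FH2} strengthened the distortion
bound of \cite{P} to a linear one, and in \cite{FH4} they studied groups of
analytic maps with a solvable normal subgroup. Lee and Miller \cite{LM} recently
excluded infinite Kazhdan groups. On the side of examples, Kapovich \cite{Ka}
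embedded all right-angled Artin groups in Hamiltonian groups.

The closest work to ours is the structure theory of a \emph{single}
zero-entropy map in genus zero, due to Franks and Handel \cite{FH3} and to
Le Calvez and Tal \cite{LT}. We use the theorems of \cite{LT} directly, and we
take from \cite{FH3} the idea of studying nested invariant continua in annular
covers.

The proof of (i)$\Rightarrow$(iv) goes as follows. An iterate of a non-trivial
Hamiltonian map of zero entropy preserves an annulus across which the rotation
number varies (\S3). If this annulus crosses its image under another element of
the group, one obtains positive entropy, as for linked twist maps \cite{De}.
Preservation of area then forces suitable sub-annuli to have finite orbits, and
the amount of twisting between them is a homomorphism on their stabilizer (\S4).
The finite permutations that arise are themselves governed by integer twisting
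numbers. This is what produces the RFRS condition rather than mere residual
finiteness. The construction for (iv)$\Rightarrow$(iii) resembles the nested
actions on the interval in \cite{N}, with slow rotations in place of
translations.

\subsection{Growth bounds in higher dimensions}

A function $w(n)\to\infty$ is a \emph{growth bound} for a group of
diffeomorphisms if $\Gamma_n(f)\succeq w(n)$ for all $f\ne1$ in the group. By
\cite{P}, the linear function is a growth bound for $\Symp_0(\Sigma)$. In
\cite[1.4.G(iv)]{P} it is asked whether there is a closed manifold of dimension
$\ge3$ for which the identity component of the group of volume-preserving
diffeomorphisms fixing a point has a growth bound. The answer is no.

\begin{theorem}\label{slow}
Let $M$ be a closed manifold of dimension $d\ge3$ with a volume form, let
$B\subset M$ be an open ball, and let $w(n)\to\infty$. There is a
divergence-free vector field, vanishing outside $B$, whose time-one map $f\ne1$
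satisfies $\Gamma_{n_j}(f)\le w(n_j)$ for some sequence $n_j\to\infty$.
\end{theorem}

Applied to $\sqrt w$, this shows that $w$ is not a growth bound. Without the
volume constraint such examples are due to Polterovich and Sodin \cite{PS}. Our
proof, given in 5.2, is a variant of the conjugation method of Anosov and Katok
\cite{AK}. The questions we do not settle are listed in 5.3.

\section{A review of the tools}

\subsection{Accessible subgroups}

A \emph{step} is the passage from a group $H$ to a subgroup
$\{h\in H:\chi(h)\in k\ZZ\}$, where $\chi:H\to\ZZ$ is a homomorphism and
$k\ge1$. A subgroup of $G$ is \emph{accessible} if it is reached from $G$ in
finitely many steps. Accessible subgroups have finite index, and their preimages
under homomorphisms are accessible. In particular the intersection of two of
them is accessible. Let $R(G)$ be the intersection of all accessible subgroups.

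\begin{lemma}\label{access}
Let $G$ be finitely generated.
\begin{itemize}
\item[\rm(a)] $G$ is RFRS if and only if $R(G)=1$. In this case there is a
sequence of steps $G=L_0\supset L_1\supset\dots$ with trivial intersection.
\item[\rm(b)] Every homomorphism from an accessible subgroup to $\RR$ vanishes
on $R(G)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $E(H)=H_1(H;\ZZ)/\text{torsion}$. In Definition \ref{rfrs}, $G_{i+1}$
is the preimage of a subgroup of finite index in the free abelian group
$E(G_i)$. By the elementary divisor theorem it is reached from $G_i$ in finitely
many steps. This gives the sequence $L_j$ and shows that $R(G)=1$.

Conversely, put $G_0=G$ and let $G_{i+1}$ be the kernel of
$G_i\to E(G_i)\otimes\ZZ/(i+1)!\,\ZZ$. These subgroups are characteristic and of
finite index. If $H\supset G_i$, if $\chi:H\to\ZZ$ is a homomorphism and if
$j\ge\max(i,k)$, then $\chi(G_{j+1})\subset k\ZZ$. By induction every accessible
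subgroup contains some $G_i$. Thus $\bigcap G_i\subset R(G)$.

(b) The image is a finitely generated free abelian group. An element with a
non-zero coordinate is excluded by one more step.
\end{proof}

\subsection{Mapping classes}

Let $P\subset\Sigma$ be finite. Mapping classes are allowed to permute
punctures. We use the following standard facts; see \cite{FM} for background.

\begin{itemize}
\item[(M1)] If a diffeomorphism of $\Sigma$ preserves $P$ and its class in
$\Mod(\Sigma\setminus P)$ has a pseudo-Anosov component, then it has positive
entropy \cite{FLP,Bo}. A class without such components has a power that is a
product of Dehn twists about disjoint curves.
\item[(M2)] An infinite subgroup of the mapping class group of a connected
hyperbolic surface of finite type either preserves a non-empty multicurve or
contains a pseudo-Anosov class \cite{I}.
\item[(M3)] A class of finite order contains a periodic homeomorphism. On a
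surface of negative Euler characteristic, a periodic homeomorphism isotopic to
the identity is the identity. Hence the kernel of
$\Mod(\Sigma\setminus P)\to\Mod(\Sigma)$ is torsion-free.
\item[(M4)] The mapping class group of a connected surface with a boundary
circle fixed pointwise is torsion-free.
\end{itemize}

\subsection{Rotation numbers}

Let $h$ be a homeomorphism of the open annulus $S^1\times\RR$ isotopic to the
identity, where $S^1=\RR/\ZZ$. Fix a lift $\wt h$, and let $\theta$ be the
angular coordinate on the universal cover. The \emph{rotation number} of a point
$z$ is
$$\ell(z)=\lim\frac1n\big(\theta(\wt h^n\wt z)-\theta(\wt z)\big),$$
where $n\to+\infty$ along the times at which the orbit visits a compact set. On
a compact invariant set, $\ell$ does not depend on the coordinates, up to a
sign and an additive integer. If $\ell$ is constant on such a set, the
convergence is uniform there.

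Compactify the annulus to a sphere by adding its two ends. Write $z\to z'$ if
every neighbourhood of $z$ has a forward iterate meeting any given neighbourhood
of $z'$. Points that lie on a common cycle $z_1\to\dots\to z_k\to z_1$ are in
the same \emph{Birkhoff class}.

\begin{theorem}[Le Calvez--Tal]\label{LCT}
Suppose that all $h$-invariant probability measures on the annulus have zero
entropy.
\begin{itemize}
\item[\rm(a)] The number $\ell(z)$ exists whenever the $\omega$-limit set of $z$
in the annulus is non-empty, and it equals $\ell(z')$ for every point $z'$ of
this set at which $\ell$ is defined. The function $\ell$ is continuous on the
set of non-wandering points at which it is defined.
\item[\rm(b)] The function $\ell$ takes at most one value on each Birkhoff class.
\item[\rm(c)] If $\ell$ takes at least two values, the two ends lie in different
Birkhoff classes.
\end{itemize}
\end{theorem}

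These are Theorems A and B and Proposition D of \cite{LT}. They are stated there
for maps without topological horseshoes, and our hypothesis excludes horseshoes
by the variational principle.

We also need the Poincar\'e--Birkhoff theorem in the form of Ker\'ekj\'art\'o
and Guillou \cite{Gu}. In this form, preservation of area is replaced by the
condition that every essential Jordan curve meets its image.

\section{Twisting in an annulus}

\subsection{Twist families}

In the next definition, closures and frontiers are taken in $U$.

\begin{definition}
A \emph{twist family} for $F\in\Symp_0(\Sigma)$ consists of
\begin{itemize}
\item an open annulus $U\subset\Sigma$, identified with $S^1\times\RR$, such
that $F$ preserves $U$ and each of its ends $+$ and $-$;
\item a lift of $F|_U$, with rotation number $\ell$;
\item $F$-invariant open sets $B_s\subset U$, where $s$ runs over an open
interval $J$.
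\end{itemize}
They are required to satisfy the following conditions.
\begin{itemize}
\item[(T1)] $B_s\cup\{+\}$ is an open disc in the sphere $U\cup\{+,-\}$. There
are essential smooth Jordan curves $C^+,C^-\subset U$ such that every $B_s$
contains $C^+$ with its $+$ side, and $\ov{B_s}$ misses $C^-$ and its $-$ side.
\item[(T2)] $\ov{B_t}\subset B_s$ for $s<t$. The compact invariant set
$\ov{B_s}\setminus B_t$ is called a \emph{band}.
\item[(T3)] $\ell$ exists and is continuous on every band, and $\ell=s$ on
$\partial B_s$.
\item[(T4)] If $U$ is contractible in $\Sigma$, the disc bounded by $C^+$ lies
on its $+$ side.
\end{itemize}
\end{definition}

\begin{proposition}\label{twist}
If $f\in\Ham(\Sigma)\setminus\{1\}$ has zero entropy, then some iterate of $f$
has a twist family.
\end{proposition}

The proof takes up the rest of this section.

\subsection{An annular cover}

By \cite[Theorem 1.1]{FH1}, $f$ has a periodic orbit $P$ with more than one
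point. Put $S=\Sigma\setminus P$. The class of $f$ in $\Mod(S)$ is non-trivial,
so it has infinite order by (M3). By (M1), some iterate $F$ of $f$ is isotopic
on $S$ to a non-trivial product of powers of Dehn twists about disjoint,
pairwise non-isotopic curves.

Give $S$ the complete hyperbolic metric in a conformal class that is smooth on
$\Sigma$, and take the twist curves to be geodesics. Let $c$ be one of them, with
non-zero exponent $\pm m$, where $m>0$. Let $\wt c$ be a lift of $c$ to the
universal cover $\wt S$, and let $T$ generate its stabilizer. Put
$\calA=\wt S/\langle T\rangle$. Adding the two open arcs at infinity turns
$\calA$ into a closed annulus $\ov\calA$.

Lifts of $F$ are quasiconformal. Hence they extend to the circle at infinity,
and the extension depends only on the isotopy class. The lifts of the twist
curves cut $\wt S$ into regions, two of which are adjacent to $\wt c$. Choose
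the lift $\wt F$ that fixes the ideal points of one of these two regions. It
commutes with $T$ and acts as $T^{\pm m}$ on the ideal points of the other. So
$\wt F$ induces a homeomorphism $\wh F$ of $\ov\calA$. After possibly replacing
$T$ by $T^{-1}$, its boundary rotation numbers are $0$ and $m$.

The map $\wh F$ preserves the lifted area on $\calA$, which is infinite. Let
$O\subset\calA$ be an open set that contains a neighbourhood of one end and
misses a neighbourhood of the other. Then
\begin{equation}\tag{3.2.A}\label{exact}
\area(\wh F O\setminus O)=\area(O\setminus\wh F O).
\end{equation}
Indeed, the difference of the two sides does not depend on $O$, up to sign, and
it is the area of a cylinder in $\Sigma$ joining $c$ to $F(c)$. All such
cylinders have the same area, because every map of a torus to $\Sigma$ has
degree zero. The cylinder traced by a Hamiltonian isotopy has area zero.

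By \eqref{exact}, every essential Jordan curve meets its image under any iterate
of $\wh F$. The Poincar\'e--Birkhoff theorem therefore gives periodic points of
$\wh F$ with every rational rotation number in $(0,m)$.

An invariant probability measure on $\calA$ is a countable-to-one extension of
an $F$-invariant measure on $\Sigma$, so it has zero entropy. The same is true
for measures on the boundary circles. Thus Theorem \ref{LCT} applies to $\calA$.
It also applies to the open annulus obtained by attaching to $\ov\calA$ two
collars, on which $\wh F$ is extended as a product. Consequently $\ell$ is
defined everywhere on $\ov\calA$, and is continuous on the compact set
$\Omega\subset\ov\calA$ of non-wandering points. Moreover, if $0<\ell(z)<m$,
then $z\in\calA$ and the forward orbit of $z$ does not converge to an end of
$\calA$.

\subsection{Level sets of the rotation number}

For an interval $I$ put $Z(I)=\{z\in\Omega:\ell(z)\in I\}$.

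\begin{lemma}\label{levels}
There is an open interval $J_0\subset(0,m)$ with the following property. For
every open interval $I\subset J_0$, the set $Z(I)$ is non-empty, open and
relatively compact in $\calA$, and each of its components is invariant and
contains an essential Jordan curve.
\end{lemma}

\begin{proof}
Let $e,e'$ be the ends of $\calA$. By Theorem \ref{LCT}(c) we may assume that
$e\not\to e'$. Let $W$ be a small open neighbourhood of $e$, and put
$O=\bigcup_{n\ge0}\wh F^nW$. Then $O$ misses a neighbourhood of $e'$, and
$\wh FO\subset O$. By \eqref{exact}, $O$ is invariant up to a null set. Hence,
if an open set misses $O$, its whole orbit misses $O$.

This has two consequences. First, $e'\not\to e$, so the argument applies to both
ends and to both $\wh F$ and $\wh F^{-1}$. Second, if $e\not\to z$, then the
whole orbit of some neighbourhood of $z$ misses a neighbourhood of $e$. Using
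$\wh F^{-1}$, we get the same conclusion if $z\not\to e$.

Thus a point $z\in\calA$ outside the Birkhoff classes of $e$ and $e'$ has a
neighbourhood whose orbit is relatively compact. This orbit has finite area, so
$z$ lies in the interior of $\Omega$ by Poincar\'e recurrence.

By Theorem \ref{LCT}(b), $\ell$ takes at most two values on these two classes.
Choose $J_0$ so that its closure lies in $(0,m)$ and avoids these values. Then
$Z(\ov{J_0})$ is a compact subset of $\calA$ contained in the interior of
$\Omega$. So $Z(I)$ is open and relatively compact. It is non-empty because it
contains periodic points.

Let $Z$ be a component of $Z(I)$. By recurrence, $\wh F^qZ=Z$ for some $q\ge1$.
Suppose that $Z$ contains no essential loop. Then $\theta$ has a continuous
branch on $Z$, and the displacement of $\wt F^q$ on $Z$ equals
$\theta\circ\wh F^q-\theta+p$ for a constant integer $p$. Hence $\ell=p/q$ at
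recurrent points of $Z$, and by continuity on all of $\ov Z$. But then
$\partial Z\subset Z(I)$, which is impossible.

So $Z$ contains an essential loop, and therefore an essential Jordan curve. The
components of $Z(I)$ are linearly ordered along the annulus, and $\wh F$
preserves this order. Being periodic, each of them is invariant.
\end{proof}

\begin{lemma}\label{inject}
The projection $\calA\to S$ is injective on $Z(J_0)$.
\end{lemma}

\begin{proof}
Otherwise there are $x\in\wt S$ and a deck transformation
$Q\notin\langle T\rangle$ such that both $x$ and $Q^{-1}x$ lie over $Z(J_0)$.
The $\wt F$-orbits of these two points stay within a bounded distance of
$\wt c$. Put $Q_n=\wt F^nQ\wt F^{-n}$, a deck transformation outside
$\langle T\rangle$. Since $\wt F^nx=Q_n\wt F^nQ^{-1}x$, the point $\wt F^nx$ is
also within a bounded distance of $Q_n\wt c$.

Choose integers $k_n$ so that $T^{-k_n}\wt F^nx$ stays in a compact set. Then
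$k_n/n\to\ell(x)$, and $T^{-k_n}Q_n\wt c$ runs through a finite set of lifts of
$c$, all different from $\wt c$. Let $\xi$ be an endpoint of $\wt c$. It is fixed
by $\wt F$, so $Q_n\xi=\wt F^nQ\xi$. Hence $T^{-k_n}\wt F^n(Q\xi)$ runs through
a finite set of ideal points, none of which is an endpoint of $\wt c$. This
means that the boundary point $Q\xi$ has rotation number $\ell(x)$. That is
impossible, since $0<\ell(x)<m$.
\end{proof}

\subsection{Proof of Proposition \ref{twist}}

Take two open intervals $I_1,I_2\subset J_0$ with disjoint closures, and
components $Z_i$ of $Z(I_i)$. Let $U$ be the union of all closed annuli bounded
by an essential Jordan curve in $Z_1$ and one in $Z_2$. Any two such annuli lie
in the interior of a third. Hence $U$ is an open annulus. It contains
$Z_1\cup Z_2$, and it is invariant and relatively compact. In particular
$U\subset\Omega$, so $\ell$ is continuous on $U$.

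By Lemma \ref{inject}, two such curves project to disjoint simple closed curves
in $S$ homotopic to $c$. The projections bound an embedded annulus, whose lift
is the annulus between the original curves. Thus $U$ embeds in $\Sigma$.

Name the ends of $U$ in accordance with (T4), and number the $Z_i$ so that $Z_2$
is on the $+$ side of $Z_1$. After changing the sign of $\theta$ if necessary,
there are $a<b$ with $\ell<a$ on $Z_1$ and $\ell>b$ on $Z_2$. Choose essential
smooth Jordan curves $C^-\subset Z_1$ and $C^+\subset Z_2$.

For $s\in J=(a,b)$, let $K_s$ be the component of $\{z\in U:\ell(z)\le s\}$
containing $Z_1$. Let $B_s$ be the component of $U\setminus K_s$ containing
$Z_2$. Both sets are invariant. The set $K_s$ contains a neighbourhood of $C^-$
and misses $C^+$. Hence $B_s\cup\{+\}$ is a complementary component in the sphere
of the continuum formed by $K_s$ and the closed $-$ side of $C^-$. This gives
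(T1).

On $\partial B_s\subset K_s$ we have $\ell\le s$. A point of $K_s$ with $\ell<s$
is interior to $K_s$, so in fact $\ell=s$ on $\partial B_s$. This gives (T3). If
$s<t$, then $K_s\subset K_t$ and $K_s$ misses $\partial B_t$. So the connected
set $\ov{B_t}$ misses $K_s$ and lies in $B_s$. This gives (T2). \qed

\section{Groups of zero entropy}

Throughout this section $G\subset\Symp_0(\Sigma)$ is a finitely generated group
all of whose elements have zero entropy.

\subsection{The two sides of a band}

Consider a twist family. Let $\wt U$ be a component of the preimage of $U$ in
the universal cover $\HH$ of $\Sigma$, and let $\Delta$ be its stabilizer in the
deck group. The group $\Delta$ is trivial if $U$ is contractible, and infinite
cyclic otherwise. The lifts $\wt C^\pm\subset\wt U$ of $C^\pm$ are Jordan curves
or proper lines, and each has a $+$ side and a $-$ side in $\HH$.

Let $O^U_s$ be the component of $U\setminus\ov{B_s}$ containing $C^-$. Put
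\begin{align*}
I_s&=(\text{preimage of $B_s$ in $\wt U$})\cup(\text{$+$ side of $\wt C^+$}),\\
O_s&=(\text{preimage of $O^U_s$ in $\wt U$})\cup(\text{$-$ side of $\wt C^-$}).
\end{align*}
These are disjoint connected open subsets of $\HH$. For $s<t$ the set
$U\setminus B_s$ is connected by (T1), and it misses $\ov{B_t}$. Therefore
\begin{equation}\tag{4.1.A}\label{sides}
\ov{I_t}\subset I_s\quad\text{and}\quad\HH\setminus I_s\subset O_t
\qquad\text{for }s<t.
\end{equation}

The band $A=\ov{B_s}\setminus B_t$ lifts to $\wt A=\ov{I_s}\setminus I_t$. We
call $I=I_t$ and $O=O_s$ its \emph{sides}. A \emph{crossing} of $A$ is a path in
$A$ with one endpoint on $\partial B_s$ and the other on $\partial B_t$. Any path
from $I$ to $O$ has a subpath that projects to a crossing. The \emph{winding} of
a path in $U$ is the absolute value of the increment of $\theta$ along it.

If $g\in\Symp_0(\Sigma)$, then $g$ carries a twist family for $F$ to one for
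$gFg^{-1}$, and any lift of $g$ carries sides to sides.

\subsection{Linked bands}

\begin{lemma}\label{linked}
Let $A$ and $A'$ be bands of twist families for $F$ and $F'$, with sides $I,O$
and $I',O'$. Suppose that the four sets
$$I\cap I',\qquad I\cap O',\qquad O\cap I',\qquad O\cap O'$$
are non-empty. Then $F'^NF^N$ has positive entropy for all large $N$.
\end{lemma}

\begin{proof}
Write $A=\ov{B_s}\setminus B_t$. We first find $W>0$ with the following
property.
\begin{itemize}
\item[$(*)$] Every path in $A$ of winding greater than $W$ has a lift to $\wt U$
that meets both $I'$ and $O'$.
\end{itemize}
The connected open set $I'$ contains a path from $I$ to $O$. Passing to a
subpath, we may assume that it lies between $\wt C^-$ and $\wt C^+$, and hence
in $\wt U$. Lift it to the universal cover $\RR^2$ of $U$. Prolong it, over $B_t$
and over $O^U_s$, to a proper path that joins the two ends and along which
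$\theta$ is bounded. Do the same with $O'$ in place of $I'$. Both prolonged paths
lie in some strip $|\theta|\le w$.

A path in $A$ of winding greater than $W=2w+2$ has a lift that traverses this
strip, and so meets both prolonged paths. It cannot meet the added parts, since
these do not lie over $A$. This proves $(*)$.

By $(*)$, a path in $A$ of winding greater than $W$ contains a crossing of $A'$.
It is not contained in $A'$: a connected set lying over $A'$ and meeting $\wt A'$
is contained in $\wt A'$, and so misses $I'$. The hypotheses are symmetric, so
we may assume that the same holds with $A$ and $A'$ interchanged. We also
enlarge $W$ so that some smooth crossing $\gamma$ of $A$ has winding at most $W$.

The rotation numbers on $\partial B_s$ and $\partial B_t$ are different, and the
convergence to them is uniform. Hence for large $N$ the map $F^N$ takes every
crossing of $A$ of winding at most $W$ to a path in $A$ of winding greater than
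$3W$. Cut this path into three pieces, each of winding greater than $W$. The
first and the last piece each contain a crossing of $A'$. These crossings lie in
$A\cap A'$, so their winding in $U'$ is at most $W$. The same statement holds
for $F'^N$, with the bands interchanged.

Put $h=F'^NF^N$. By induction, $h^n\gamma$ contains $4^n$ crossings of $A$ with
disjoint parameter intervals. So its length is at least
$4^n\operatorname{dist}(\partial B_s,\partial B_t)$. By Yomdin's theorem
\cite{Y}, the exponential growth rate of the length of a smooth arc under a
$C^\infty$ map is at most the entropy. Hence $h$ has entropy at least $\log4$.
\end{proof}

\subsection{Invariant discs and annuli}

Fix an element $F\in G$ with a twist family. For $r\in J$ put
$$V_r=\bigcup_{s>r}I_s,\qquad B^r=\bigcup_{s>r}B_s.$$
If $U$ is contractible, then by (T1) and (T4) the set $V_r$ is an increasing
union of lifts of embedded closed discs. It therefore projects homeomorphically
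onto an open disc $D_r\subset\Sigma$.

Every $g\in\Symp_0(\Sigma)$ has a \emph{canonical lift} $\wt g$ to $\HH$. It
commutes with the deck group and moves points a bounded distance.

\begin{proposition}\label{invariant}
Let $g\in G$ and $r\in J$.
\begin{itemize}
\item[\rm(a)] If $U$ is contractible, then $gD_r=D_r$ or
$gD_r\cap D_r=\emptyset$.
\item[\rm(b)] If $U$ is not contractible, then $\wt gV_r=V_r$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply Lemma \ref{linked} to $F$ and $F'=gFg^{-1}$. Since $F'^NF^N\in G$, no
choice of bands and lifts can make all four intersections non-empty. Areas are
measured in $\HH/\Delta$.

\medskip\noindent\textbf{Step 1: the flux vanishes in case (b).}
The number
$$\phi(g)=\area(\wt gI_s\setminus I_s)-\area(I_s\setminus\wt gI_s)$$
does not depend on $s$. Up to sign it is the flux of $g$ through the core of
$U$, and it is additive in $g$. Suppose that $\phi(g)\ne0$. Replacing $g$ by a
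power, we may assume that $\phi(g)>\area(\Sigma)$.

Choose $s_0<s_1<s_2<s_3<s_4$ in $J$. The open set $B_{s_2}\cap O^U_{s_3}$
contains $\partial B_s$ for $s_2<s<s_3$. So it separates the ends of $U$, and
contains an essential smooth Jordan curve $C$. Let $\wt C\subset\wt U$ be its
lift.

If $C$ and $gC$ were disjoint, they would bound an embedded annulus of area
$\phi(g)$, which is too large. Hence $\wt C$ meets $Q\wt g\wt C$ at some point
$x$, for some deck transformation $Q$. Use the lift $Q\wt g$ to define the primed
sides. The point $x$ lies in the side $I$ of the band with parameters
$(s_1,s_2)$, and in the side $O$ of the band with parameters $(s_3,s_4)$. The
same is true for the primed bands. We can therefore choose the two bands so that
$x$ lies in any prescribed one of the four intersections. It remains to see that
some three of the intersections are non-empty for all these choices.

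Up to a bounded neighbourhood of the axis of $\Delta$, the sides $I$ and $O$ are
the two half-planes bounded by this axis. Similarly $I'$ and $O'$ are, up to a
bounded neighbourhood, the images of these half-planes under $Q$.

If $Q\notin\Delta$, the axis and its image are disjoint and have no common
endpoint, because $C$ is simple. Then three of the four intersections are
non-empty near infinity.

If $Q\in\Delta$, then $I\cap I'$ and $O\cap O'$ are non-empty near infinity.
Moreover, $I'=\wt gI_t$ with $t\in\{s_2,s_4\}$ is not contained in $I_{s_0}$,
since otherwise $\phi(g)\le\area(I_{s_0}\setminus I_t)\le\area(\Sigma)$. By
\eqref{sides}, $O\cap I'\ne\emptyset$.

In both cases we have a contradiction. Hence $\phi(g)=0$.

\medskip\noindent\textbf{Step 2: comparison of areas.}
Write $V=V_r$. In case (b) put $\bar g=\wt g$. In case (a) assume that $gD_r$
meets $D_r$, and choose a lift $\bar g$ such that $\bar gV$ meets $V$. We must
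show that $\bar gV=V$. If not, then after possibly replacing $g$ and $\bar g$ by
their inverses there is a point $x'\in\bar gV\setminus V$. Take also a point
$y\in V\cap\bar gV$.

Choose $t'>r$ such that $y,x'\in\bar gI_{t'}$, and choose $r<s''<s'<t'$. The set
$V\setminus I_{s''}$ has positive area. Hence $V$ is not contained in
$\bar gI_{s''}$: in case (a) because $\bar g$ preserves area, and in case (b)
because $\phi(g)=0$. Take $x\in V\setminus\bar gI_{s''}$. Finally choose $t>r$
such that $y,x\in I_t$, and choose $r<s<t$.

Consider the sides $I=I_t$, $O=O_s$, $I'=\bar gI_{t'}$ and $O'=\bar gO_{s'}$. By
\eqref{sides},
$$y\in I\cap I',\qquad x\in I\cap O',\qquad x'\in O\cap I'.$$
The set $O\cap O'$ is non-empty near infinity. This is a contradiction.
\end{proof}

\subsection{Permuted discs}

In case (a) the orbit of $D_r$ is a family of disjoint discs of equal area, so it
is finite. We need to know that its stabilizer is not an arbitrary subgroup of
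finite index.

\begin{lemma}\label{discs}
If $G$ permutes pairwise disjoint open discs $E_1,\dots,E_n\subset\Sigma$, then
some accessible subgroup of $G$ preserves each of them.
\end{lemma}

\begin{proof}
Choose points $v_i\in E_i$, and put $S=\Sigma\setminus\{v_1,\dots,v_n\}$. Given
$g\in G$, compose it with an isotopy, supported in the discs, that brings the
points $g(v_i)$ back to marked points. Since the discs are simply connected, the
resulting class $\beta(g)\in\Mod(S)$ is well defined, and $\beta$ is a
homomorphism. The group $\Lambda=\beta(G)$ maps trivially to $\Mod(\Sigma)$. It
suffices to find an accessible subgroup of $\Lambda$ fixing all the punctures.

No element of $\Lambda$ has a pseudo-Anosov component. Indeed, a power $g^k$
preserves each $E_i$. It has a fixed point in each $E_i$, by Poincar\'e
recurrence and Brouwer's translation theorem. The class $\beta(g^k)$ is
conjugate to the class of $g^k$ relative to these fixed points, and (M1) applies.

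Choose a maximal $\Lambda$-invariant multicurve in $S$, possibly empty, and call
its complementary components \emph{pieces}. By maximality and (M2), the
stabilizer of each piece $Y$ has finite image in $\Mod(Y)$. Here the boundary
curves of $Y$ are treated as punctures.

\medskip\noindent\textbf{Step 1: $\Lambda$ acts trivially on some piece.}
For each piece, fill in its punctures and the discs in $\Sigma$ attached to its
boundary. Since $\chi(\Sigma)<0$, for some piece $Y$ this yields an essential
subsurface $\wh Y\subset\Sigma$ of negative Euler characteristic. Elements of
$\Lambda$ are isotopic to the identity on $\Sigma$. Hence they preserve $Y$ and
induce the trivial class on $\wh Y$. The class induced on $Y$ has finite order,
so it contains a periodic homeomorphism. This extends to a periodic
homeomorphism of $\wh Y$, which is the identity by (M3).

\medskip\noindent\textbf{Step 2: passing to an adjacent piece.}
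Suppose that a subgroup $\Lambda'\subset\Lambda$ preserves a piece $Y_1$ and acts
trivially on it. Let $Y_2\ne Y_1$ be adjacent to $Y_1$ along a curve $c$, and let
$x\in c$. Each element of $\Lambda'$ has a representative that is the identity on
$\ov{Y_1}$ and preserves $Y_2$. The centralizer of $\pi_1(\ov{Y_1},x)$ in
$\pi_1(S,x)$ is trivial, so the action of this representative on $\pi_1(S,x)$
depends only on the element. Restriction to $Y_2$ therefore gives a homomorphism
from $\Lambda'$ to the mapping class group of $Y_2$ with the boundary curve $c$
fixed pointwise.

The latter group is a central extension of a subgroup of $\Mod(Y_2)$ by the
cyclic group generated by the twist about $c$. It is torsion-free by (M4). The
image of $\Lambda'$ is thus a torsion-free group with a centra cyclic subgroup
of finite index, so it is trivial or infinite cyclic. Hence the kernel of the
action of $\Lambda'$ on $Y_2$ is obtained from $\Lambda'$ by a single step.

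\medskip
The surface is connected and has finitely many pieces. Starting from Step 1 and
repeating Step 2, we reach an accessible subgroup that acts trivially on all
pieces. It fixes all the punctures.
\end{proof}

\subsection{Proof of Theorem \ref{main}, (i)$\Rightarrow$(iv)}

By Lemma \ref{access}(a) we must show that $R(G)=1$. Suppose that
$1\ne f\in R(G)$. The flux is a homomorphism
$\Symp_0(\Sigma)\to H^1(\Sigma;\RR)$ with kernel $\Ham(\Sigma)$ (see
\cite[2.2]{P}). By Lemma \ref{access}(b), $f$ is Hamiltonian. By Proposition
\ref{twist}, an iterate $F\in R(G)$ of $f$ has a twist family.

Note that $\ell=r$ on $\partial B^r$. Indeed, every point of $\partial B^r$ is a
limit of points of $\partial B_s$ as $s\searrow r$. Further, the compact sets
$\ov{B^r}\setminus B^{r'}$ decrease to $\partial B^r$ as $r'\searrow r$. So we
can choose
$$r_0<r_1<r_1'<r_2<r_2'<r_3$$
in $J$ such that $\sup_{X_1}\ell<\inf_{X_2}\ell$, where
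$X_i=B^{r_i}\setminus B^{r_i'}$. Both sets $X_i$ have positive area.

There is an accessible subgroup $H$ each of whose elements has a lift preserving
$V_r$ for all six of these values of $r$. In the non-contractible case take
$H=G$, by Proposition \ref{invariant}(b). In the contractible case, apply
Proposition \ref{invariant}(a) and Lemma \ref{discs} to each of the six nested
discs $D_r$, and intersect the resulting subgroups.

Let $U_0$ be the component of $B^{r_0}\setminus\ov{B^{r_3}}$ whose frontier meets
$\partial B^{r_0}$. By (T1), it is an open disc with a non-separating continuum
removed. Thus it is an essential open sub-annulus of $U$, and it contains the
compact sets $\ov{X_1}$ and $\ov{X_2}$. The group $H$ preserves $X_1$, $X_2$,
$U_0$ and each end of $U_0$.

For $h\in H$ choose a lift $\check h$ of $h|_{U_0}$ to the universal cover of
$U_0$. The displacement $\delta_h=\theta\circ\check h-\theta$ is a continuous
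function on $U_0$. It is determined by $h$ up to an integer constant, and
$\delta_{hh'}=\delta_h\circ h'+\delta_{h'}$ up to such a constant. Since $H$
preserves area, the formula
$$\chi(h)=\frac1{\area X_2}\int_{X_2}\delta_h-\frac1{\area X_1}\int_{X_1}\delta_h$$
defines a homomorphism $H\to\RR$. By the ergodic theorem, $\chi(F)$ is the mean
of $\ell$ over $X_2$ minus its mean over $X_1$. Hence $\chi(F)>0$, which
contradicts Lemma \ref{access}(b). \qed

\section{Constructions}

\subsection{Proof of Theorem \ref{main}, (iv)$\Rightarrow$(iii)}

We construct an action on $\CC$ supported in the closed unit disc. After
rescaling, it can be placed in a Darboux chart of $\Sigma$. An area-preserving
diffeomorphism supported in a disc is Hamiltonian.

Fix a smooth function $\varphi$ equal to $1$ on $[0,\frac12]$ and to $0$ on
$[\frac34,\infty)$. Consider the flow
$\tau^\alpha(z)=e^{2\pi i\alpha\varphi(|z|^2)}z$. It is a rotation on the
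\emph{core} $\{|z|^2\le\frac12\}$. We have $|d\tau^\alpha|\le1+C|\alpha|$
everywhere, and $\sup|d\tau^\alpha|\ge c|\alpha|$ outside the core, for some
constants $C,c>0$. For a round disc $b$, let $\tau_b^\alpha$ be the conjugate of
$\tau^\alpha$ by a similarity taking the unit disc to $b$.

Fix a finite symmetric generating set of $G$, with word length $\|\cdot\|$. By
Lemma \ref{access} there are steps $L_{j+1}=\{h\in L_j:\psi_j(h)\in m_j\ZZ\}$
with $L_0=G$ and $\bigcap L_j=1$. We construct area-preserving actions $\rho_j$
of $G$, subgroups $H_j\subset L_j$ of finite index, and closed round discs $b_j$,
such that
\begin{itemize}
\item each $\rho_j(g)$ acts on $b_j$ as a rigid motion;
\item $H_j$ fixes $b_j$ pointwise, and $\rho_j(g)b_j\cap b_j=\emptyset$ for
$g\notin H_j$.
\end{itemize}
Start with the trivial action, $H_0=G$ and the unit disc.

If $\psi_j$ vanishes on $H_j$, change nothing at stage $j$. Otherwise, divide
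$\psi_j|_{H_j}$ by an integer to get a surjection $\chi:H_j\to\ZZ$, and let $k$
be a large multiple of $m_j$. Choose a set $\mathcal T\ni1$ of representatives
for $G/H_j$. For $g\in G$ and $t\in\mathcal T$, write $gt=t'h$ with
$t'\in\mathcal T$ and $h\in H_j$, and put $\alpha(g,t)=\chi(h)/k$. Define
$$\rho_{j+1}(g)=\rho_j(g)\circ\prod_{t\in\mathcal T}
\tau_{\rho_j(t)b_j}^{\alpha(g,t)}.$$
This is an action, because $\rho_j(g)$ maps $\rho_j(t)b_j$ rigidly onto
$\rho_j(t')b_j$, and $\alpha(g'g,t)=\alpha(g',t')+\alpha(g,t)$.

An element $h\in H_j$ now rotates the core of $b_j$ by the angle
$2\pi\chi(h)/k$. Put $H_{j+1}=\chi^{-1}(k\ZZ)\subset L_{j+1}$. Let $b_{j+1}$ be a
small disc in the core whose $k$ rotated copies are pairwise disjoint. Both
conditions then hold at stage $j+1$.

The numbers $k\alpha(g,t)$ do not depend on $k$. So we can take $k$ so large
that, for every generator $s$, we have $|\alpha(s,t)|\le1$ for all $t$, and
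$\rho_{j+1}(s)$ is $2^{-j}$-close to $\rho_j(s)$ in the $C^j$-norm. The actions
$\rho_j$ then converge in $C^\infty$ to an area-preserving action $\rho$.

Let $K_j=\bigcup_t\rho_j(t)b_j$. These sets decrease. On $K_j\setminus K_{j+1}$,
all the maps $\rho_i(g)$ with $i>j$ coincide, and they are compositions of rigid
motions with twists $\tau^{\alpha(g,t)}$, where $|\alpha(g,t)|\le\|g\|$. On $K_i$
the map $\rho_i(g)$ is locally rigid. Hence $|d\rho_i(g)|\le1+C\|g\|$ everywhere.
Passing to the limit,
$$\|d\rho(g)\|_\infty\le1+C\|g\|,\qquad\text{so}\qquad n\succeq\Gamma_n(\rho(g)).$$

If $g\ne1$, then $g\in H_j\setminus H_{j+1}$ for some $j$. On the part of $b_j$
outside its core, $\rho(g)$ equals the non-trivial twist $\tau_{b_j}^{\chi(g)/k}$.
Thus $\rho$ is faithful and $\Gamma_n(\rho(g))\succeq n$. \qed

\subsection{Proof of Theorem \ref{slow}}

The idea is to average out each flow by a much slower rotation, and then to
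average out that rotation in its turn. We first arrange a sequence of flows for
which this is possible. By a \emph{box} we mean a product of bounded open
intervals.

\begin{lemma}\label{tower}
A small ball in $B$ contains open sets $W_1\subset W_2\subset\dots$ and carries
compactly supported divergence-free vector fields $X_0\ne0,X_1,X_2,\dots$ with
the following properties. For $j\ge1$ there are coordinates
$$W_j=(\RR/\lambda_j\ZZ)\times N_j,\qquad N_j\subset\RR^{d-1}\text{ a box},$$
in which the volume form is constant, and
\begin{itemize}
\item[\rm(a)] $X_j=\partial_\theta$ on $W_j$, where $\theta$ is the circle
coordinate;
\item[\rm(b)] $X_{j-1}$ is supported in $W_j$ and equals $a_j(\theta)Y_j$, where
$a_j$ has zero mean and $Y_j$ is a compactly supported divergence-free field on
$N_j$.
\end{itemize}
\end{lemma}

\begin{proof}
We first build the $W_j$ as abstract manifolds. Choose any $W_1$ and any non-zero
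$X_0$ as in (b). This is possible because $d-1\ge2$.

Given $W_j$, write $N_j=(0,l)\times Q$, and let $Q'$ be a slightly larger box
containing $\ov Q$. The manifold $E=(\RR/\lambda_j\ZZ)\times Q'$ is the product
of a planar annulus and a box, possibly of dimension zero. So it has a relatively
compact volume-preserving embedding in a box $N_{j+1}\subset\RR^{d-1}$ of only
slightly larger volume. Let $\lambda_{j+1}$ be slightly larger than $l$. Then
$$W_j=(0,l)\times(\RR/\lambda_j\ZZ)\times Q\ \subset\
(\RR/\lambda_{j+1}\ZZ)\times N_{j+1}=W_{j+1}.$$
Let $Y_{j+1}$ be the field on $E$ that rotates the circle $\RR/\lambda_j\ZZ$ with
speed $\beta$, where $\beta$ is a compactly supported function on $Q'$ equal to
$1$ on $Q$. Extend it by zero to $N_{j+1}$. Let $a_{j+1}$ be a function of zero
mean on $\RR/\lambda_{j+1}\ZZ$ equal to $1$ on $[0,l]$. The field
$X_j=a_{j+1}Y_{j+1}$ satisfies (a) on $W_j$ and (b) on $W_{j+1}$.

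We can make the increments of volume summable. Each $W_j$ has compact closure in
a box inside $W_{j+1}$. Hence $\bigcup W_j$ is a union of smooth closed balls,
each lying in the interior of the next. By the disc theorem \cite{Pa} it is
diffeomorphic to $\RR^d$. Its volume is finite. So by \cite{GS}, after we
multiply the volume form by a constant, it is diffeomorphic to a small open ball
in $B$ by a volume-preserving map.
\end{proof}

We may assume that the time-one map of $X_0$ moves some point $x_0$. We shall
choose integers $n_j\to\infty$ inductively. Put $\epsilon_0=1$ and
$\epsilon_j=\lambda_j/n_j$. Let $A_j$ be a periodic primitive of $a_j$, and
define a volume-preserving diffeomorphism supported in $W_j$ by
$$h_j(\theta,z)=\Big(\theta,\
\exp\big(\tfrac{\epsilon_{j-1}}{\epsilon_j}A_j(\theta)Y_j\big)z\Big).$$
By (a) and (b), $(h_j)_*(\epsilon_jX_j)=\epsilon_jX_j+\epsilon_{j-1}X_{j-1}$. Put
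$\Phi_0=1$, $\Phi_j=h_1\cdots h_j$ and $\xi_j=(\Phi_j)_*(\epsilon_jX_j)$. Then
\begin{equation}\tag{5.2.B}\label{close}
\xi_j=\xi_{j-1}+\epsilon_j(\Phi_{j-1})_*X_j .
\end{equation}

Let $f_j$ be the time-one map of $\xi_j$, and let $T_j$ be the time-$\lambda_j$
map of $X_j$. By (a), $T_j$ is the identity on $W_j$. It therefore commutes with
$\Phi_j$, which is supported in $W_j$. Hence
$$f_j^{\,n_j}=\Phi_jT_j\Phi_j^{-1}=T_j .$$

Neither $T_j$ nor $\Phi_{j-1}$ depends on $n_j$. By \eqref{close}, we can take
$n_j$ so large that
\begin{itemize}
\item $w(n_j)>\Gamma_1(T_j)=\Gamma_{n_j}(f_j)$;
\item $\xi_j$ is $2^{-j}$-close to $\xi_{j-1}$ in the $C^j$-norm;
\item the strict inequalities $\Gamma_{n_i}(f_j)<w(n_i)$ for $i<j$ and
$\operatorname{dist}(x_0,f_jx_0)>\frac12\operatorname{dist}(x_0,f_0x_0)$, which
hold for $f_{j-1}$, continue to hold for $f_j$.
\end{itemize}
The fields $\xi_j$ converge in $C^\infty$ to a divergence-free field vanishing
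outside $B$. Its time-one map $f$ moves $x_0$ and satisfies
$\Gamma_{n_i}(f)\le w(n_i)$ for all $i$. \qed

\subsection{Epilogue}

Theorem \ref{main} is a statement about genus at least two. It fails on the
sphere, where rotation groups contain torsion while RFRS groups do not. We have
not treated the torus, where Step 1 of Lemma \ref{discs} is not available.

The construction in 5.2 does not preserve a symplectic form. It leaves open the
other question of \cite{P}, namely whether a non-trivial Hamiltonian
diffeomorphism of a closed manifold with $\pi_2=0$ can violate the bound
$\Gamma_n\succeq n$.

Finally, we do not classify groups that contain elements of positive entropy.
Theorem \ref{main} suggests the following form of the Tits alternative.

\medskip\noindent\textbf{Open problem.} Is every finitely generated subgroup of
$\Symp_0(\Sigma)$ without non-abelian free subgroups RFRS?

\end{document}
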